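\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,times}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\dec}{\mathrm{dec}}
\newcommand{\ev}{\mathrm{ev}}

\begin{document}
\title{Almost Polynomial Hardness of Satisfiable CSPs and of\\ Independent Sets in $2$-Colorable Hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
H\aa stad showed that it is hard to beat the random assignment on \emph{satisfiable} instances of {\sc Max-E3-SAT} and {\sc Max-E4-Set-Splitting}. The smallest advantage known to be hard on instances of size $N$ was $(\log N)^{-\Omega(1)}$, due to Saket. We make it almost polynomially small. Fix any $c<1/8$, let $\delta=2^{-(\log N)^c}$, and assume that NP has no quasi-polynomial time algorithms. Then no polynomial time algorithm can
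\begin{itemize}
\item satisfy a $\frac78+\delta$ fraction of the clauses of a satisfiable {\sc Max-E3-SAT} instance;
\item split a $1-2^{1-k}+\delta$ fraction of the sets of a satisfiable {\sc Max-E$k$-Set-Splitting} instance, for any fixed $k\ge4$;
\item find an independent set of relative size $\delta$ in a $2$-colorable $4$-uniform hypergraph.
\end{itemize}
We also show that NP has PCPs of quasi-polynomial size $N$ with three adaptive one-bit queries, perfect completeness and soundness $\frac12+\delta$.

All of these follow from the hardness of a linear Label Cover problem in which the honest labeling violates a constraint only when a designated side of it is zero. This restriction on the errors allows Hadamard codes to be used with perfect completeness. The proof uses neither the Long Code nor parallel repetition. Its only substantial external ingredient is the line-point low-degree test.
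\end{abstract}

\section{Introduction}
A random assignment satisfies $7/8$ of the clauses of an E3-CNF formula. A random $2$-coloring splits a $1-2^{1-k}$ fraction of the hyperedges of a $k$-uniform hypergraph. H\aa stad~\cite{Has01} proved that, for formulas and for $4$-uniform hypergraphs, it is NP-hard to gain a constant over these values even when a perfect solution exists. How small an advantage remains hard?

Saket~\cite{Sak14} showed that an advantage of $(\log N)^{-c}$ is hard for some $c>0$. He obtained the same bound for the relative size of independent sets in $2$-colorable $4$-uniform hypergraphs. This is the natural limit of reductions that use the Long Code: excluding advantage $\delta$ takes $\delta^{-\Omega(1)}$ labels, and the Long Code is exponential in the number of labels. Shorter codes have since given much stronger bounds for problems with more variables per constraint, and for linear equations with imperfect completeness. To our knowledge, the bounds for satisfiable {\sc Max-E3-SAT} and {\sc Max-E4-Set-Splitting} have not been improved.

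We improve them exponentially. A problem is called \emph{quasi-NP-hard} here if {\sc 3SAT} reduces to it in deterministic time $2^{(\log n)^{O(1)}}$. In the next four theorems $c$ is any constant in $(0,1/8)$.

\begin{theorem}\label{thm:sat}
It is quasi-NP-hard to distinguish satisfiable {\sc Max-E3-SAT} instances of size $N$ from those in which no assignment satisfies more than a $\frac78+2^{-(\log N)^c}$ fraction of the clauses.
\end{theorem}

\begin{theorem}\label{thm:pcp}
{\sc 3SAT} has a PCP of quasi-polynomial size $N$ whose verifier uses $O(\log N)$ random bits, reads three bits adaptively, has perfect completeness, and has soundness $\frac12+2^{-(\log N)^c}$.
\end{theorem}

\begin{theorem}\label{thm:split}
For every fixed $k\ge4$, it is quasi-NP-hard to distinguish satisfiable {\sc Max-E$k$-Set-Splitting} instances of size $N$ from those in which no partition splits more than a $1-2^{1-k}+2^{-(\log N)^c}$ fraction of the sets.
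\end{theorem}

\begin{theorem}\label{thm:is}
It is quasi-NP-hard to distinguish $2$-colorable $4$-uniform hypergraphs on $N$ vertices from those with no independent set of relative size $2^{-(\log N)^c}$.
\end{theorem}

The constants $7/8$, $1/2$ and $1-2^{1-k}$ are optimal; for the second see~\cite{GLST98}. Our reductions take more than the $n^{O(\log\log n)}$ time used in~\cite{Sak14}, so the complexity assumption is correspondingly stronger. We do not know whether an advantage of $N^{-\Omega(1)}$ is hard.

\subsection{Problem Definition}
An instance of {\sc Max-E3-SAT} is a list of clauses, each on three distinct variables. An instance of {\sc Max-E$k$-Set-Splitting} is a $k$-uniform hypergraph, and a partition of the vertices into two parts \emph{splits} a hyperedge that meets both parts. An instance is \emph{satisfiable} if all of its clauses can be satisfied, or all of its hyperedges split. A set of vertices is \emph{independent} if it contains no hyperedge. Constraints may be repeated, and fractions count multiplicity.

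The following problem is at the center of the paper.

\begin{definition}\label{def:game}
A \emph{linear game} consists of a bi-regular bipartite multigraph $(U,V,E)$, finite $\F_2$-vector spaces $\mc A,\mc B,\mc C$, a nonzero linear functional $\chi$ on $\mc A$, and linear maps $\phi_e:\mc A\to\mc C$ and $\psi_e:\mc B\to\mc C$ for each edge $e$. Its \emph{size} is $|E||\mc A||\mc B||\mc C|$.

A \emph{labeling} gives each $u\in U$ a label $\alpha_u\in\mc A$ with $\chi(\alpha_u)=1$, and each $v\in V$ an arbitrary label $\beta_v\in\mc B$. An edge $e=(u,v)$ is \emph{satisfied} if $\phi_e(\alpha_u)=\psi_e(\beta_v)$. It is \emph{erased} if $\phi_e(\alpha_u)=0$.
\end{definition}

Gaussian elimination decides whether all edges can be satisfied. We show that it is hard to decide whether all edges can be satisfied or erased.

\subsection{Previous Work}
H\aa stad's results~\cite{Has01} were extended to all $k\ge4$ for set splitting by Guruswami~\cite{Gur04}. Guruswami, Lewin, Sudan and Trevisan~\cite{GLST98} constructed adaptive three-query PCPs with perfect completeness and soundness $\frac12+\delta$, for constant $\delta>0$. Saket~\cite{Sak14} reached $\delta=(\log N)^{-\Omega(1)}$ for satisfiable {\sc Max-E3-SAT} and set splitting. With four literals per clause, Dinur and Guruswami~\cite{DG15} used the low-degree long code to reach $\delta=\exp(-2^{\Omega(\sqrt{\log\log N})})$.

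Without perfect completeness more was known. Khot~\cite{Kho01} composed linear Label Cover with Hadamard codes, and the work of Khot and Ponnuswami~\cite{KP06} gives hardness for {\sc Max-3Lin} with both errors equal to $2^{-(\log N)^{\Omega(1)}}$. See also~\cite{HKLT19}. In these reductions the honest proof fails some of the tests.

Hardness of coloring $2$-colorable $4$-uniform hypergraphs begins with~\cite{GHS02,Hol02}, and polylogarithmic bounds appear in~\cite{Sak14,Bha18}. Super-polylogarithmic bounds were proved in~\cite{GHHSV17,KS17,Var15,Hua15}. For $2$-colorable hypergraphs these have uniformity at least $8$, and the best is Huang's $2^{(\log N)^{1/10-o(1)}}$. For uniformity $3$, a polylogarithmic bound was obtained recently by Bhangale, Priya and Rubin-Toles~\cite{BPR26}. The recent preprints on $d$-to-$1$ games with perfect completeness~\cite{FMW26,OAI26} concern constant soundness, and are not used here.

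\subsection{Our Results}
Our main technical result is the following. It starts from the NP-complete problem of deciding whether a system of quadratic equations over $\F_2$ has a solution.

\begin{theorem}\label{thm:game}
There is a constant $r_0$ such that the following holds. Given a system of quadratic equations in $n\ge2$ variables over $\F_2$ and an integer $r\ge\max(r_0,\log n)$, one can construct in deterministic time $2^{O(r^8\log^3n)}$ a linear game, of at most that size, with these properties for $\delta=2^{1-r}$.
\begin{itemize}
\item[a.] \textnormal{YES Case:} If the system has a solution, then some labeling makes every edge satisfied or erased.
\item[b.] \textnormal{NO Case:} If it has no solution, then every labeling satisfies at most a $\delta$ fraction of the edges.
\item[c.] \textnormal{Mixing:} $\left|\E_{(u,v)\in E}[f(u)g(v)]-\E[f]\,\E[g]\right|\le\delta$ for all $f:U\to[0,1]$ and $g:V\to[0,1]$.
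\end{itemize}
\end{theorem}

Since $\beta_v=0$ is a legal label, part (b) also bounds the fraction of erased edges in the NO Case.

Theorem~\ref{thm:game} is proved in Section~\ref{sec:game}. Theorems~\ref{thm:sat} and~\ref{thm:pcp} are derived from it in Section~\ref{sec:sat}. Theorems~\ref{thm:split} and~\ref{thm:is} follow from the next statement, which is proved in Section~\ref{sec:split}.

\begin{theorem}\label{thm:density}
Fix $k\ge4$ and $c\in(0,1/8)$. Given a $k$-uniform hypergraph of size $N$, it is quasi-NP-hard to distinguish the following cases.

\noindent\textnormal{YES Case:} The hypergraph is $2$-colorable.

\noindent\textnormal{NO Case:} For every $\rho$, every set of a $\rho$ fraction of the vertices contains at least a $\rho^k-2^{-(\log N)^c}$ fraction of the hyperedges.
\end{theorem}

\subsection{Techniques}\label{sec:tech}
This section is informal. The tests of~\cite{Has01,Sak14} check a parity, except on a small set of noisy labels. Perfect completeness forces two of the queries to be correlated on that set. Both queries go to the same table, so that table must be unable to anticipate the noise. Hiding noise of rate $\delta$ in a linear code takes dimension about $1/\delta$, and hence length $2^{1/\delta}$. Replacing the Long Code by a shorter linear code does not remove this obstacle.

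We place the two correlated queries in different tables, only one of which knows the noise. Erasures are what make this possible. The third query is an auxiliary bit. On a satisfied edge it records a parity of the other two queries. On an erased edge it records the negation of the query to $u$, which is enough to satisfy the clause.

To construct the game we linearize the quadratic system, so that a solution becomes a linear functional on low-degree polynomials. Such linearizations are central to~\cite{KS17,Hua15,GRT26}. We hash the solution to an element $y$ of a large field. A true solution vanishes on all but one of the events $\{y=j\}$. When the system has no solution, a normalized functional is nonzero on almost all of them. We prove this by a variant of the moment matrix arguments of Guruswami, Ren and Tang~\cite{GRT26}.

The functional is encoded by a low-degree polynomial. The vertex $v$ holds a surface from which its values on $r$ events $\{y=j_k\}$ can be decoded, and $u$ holds a random point of that surface. This is the usual manifold-versus-point construction (see~\cite{DH13}), with a sum-check~\cite{LFKN92}. As in instance hiding~\cite{BF90}, the point reveals nothing about the events.

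The main new step is the following. An edge chooses a set $K\subseteq[r]$, hidden from both endpoints. It checks that the events in $K$ did not occur, and it compares the two labels only after multiplying them by $\prod_{k\in K}(y-j_k)$. If a checked event does occur, the multiplier is zero and the edge is erased. The vertex $u$ can support every multiplier without knowing it, by storing its value times $1,y,\dots,y^{2r}$. In the soundness proof we remove the multipliers by combining two coprime ones with B\'ezout's identity.

\section{Preliminaries}
Logarithms are to base $2$. We use the Schwartz--Zippel lemma without comment. For an $\F_2$-space $\mc A$ with dual $\mc A^*$, every $F:\mc A^*\to\mathbb R$ has an expansion $F(x)=\sum_{\alpha\in\mc A}\wh F(\alpha)(-1)^{x(\alpha)}$, and $\sum_\alpha\wh F(\alpha)^2=\E[F^2]$.

We need the line-point test in the low-agreement regime. It was first analyzed by Arora and Sudan~\cite{AS03}. We use the form due to Harsha, Kumar, Saptharishi and Sudan.

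\begin{theorem}[\cite{HKSS24}]\label{thm:ldt}
There is a constant $\vartheta\in(0,1]$ such that the following holds for all finite fields $\F_q$, all $M$ and $d$, and all $\varepsilon>\varepsilon_0>(d/q)^{\vartheta}$. Let $f:\F_q^M\to\F_q$, and let each line of $\F_q^M$ be assigned a univariate polynomial of degree at most $d$. Suppose that at a random point of a random line, the polynomial of the line agrees with $f$ with probability at least $\varepsilon$. Then some $M$-variate polynomial of degree at most $d$ agrees with $f$ on at least an $\varepsilon-\varepsilon_0$ fraction of the points.
\end{theorem}

The list version follows by a standard argument.

\begin{lemma}\label{lem:list}
Suppose $1>\eta\ge2((d+1)/q)^{\vartheta/2}$. For every $f:\F_q^M\to\F_q$ there is a set $\mc L$ of at most $2/\eta$ polynomials of degree at most $d$ with the following property. Let $p_0,p_1\in\F_q^M$ be independent and uniform. Let $b$ be a univariate polynomial of degree at most $d$, jointly distributed with $(p_0,p_1)$ in any way. Let $t\in\F_q$ be uniform and independent of these, and put $p=p_0+tp_1$. Then
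\[
\Pr\left[b(t)=f(p)\ \text{ and }\ f(p)\notin\{\Phi(p):\Phi\in\mc L\}\right]\le4\eta .
\]
\end{lemma}
\begin{proof}
Let $\mc L$ contain all polynomials of degree at most $d$ that agree with $f$ on at least an $\eta$ fraction of the points. Two of them agree on at most a $d/q\le\eta^2/4$ fraction, so inclusion-exclusion gives $|\mc L|\le2/\eta$.

Obtain $f'$ from $f$ as follows: wherever $f$ agrees with a member of $\mc L$, replace its value by that of the monomial $X_1^{d+1}$. Any polynomial of degree at most $d$ agrees with $f'$ on at most an $\eta+(d+1)/q\le2\eta$ fraction of the points. By Theorem~\ref{thm:ldt} with $\varepsilon_0=\eta$, every assignment of polynomials to lines agrees with $f'$ with probability at most $3\eta$. The event in the lemma implies $b(t)=f'(p)$, and the degenerate case $p_1=0$ has probability at most $\eta$.
\end{proof}

Both applications of Theorem~\ref{thm:game} use its soundness in the following form.

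\begin{lemma}\label{lem:decode}
Suppose that every labeling of a linear game satisfies at most a $\delta$ fraction of the edges. For each $u$ and $v$, let $a_u$ and $b_v$ be nonnegative functions on $\mc A$ and $\mc B$, each with sum at most $1$. Then
\[
\E_{e=(u,v)}\Bigg[\sum_{\substack{\chi(\alpha)=1\\ \phi_e(\alpha)=\psi_e(\beta)}}a_u(\alpha)\,b_v(\beta)\Bigg]\le\delta .
\]
\end{lemma}
\begin{proof}
Label the vertices independently. Give $u$ each legal label $\alpha$ with probability at least $a_u(\alpha)$, and give $v$ each label $\beta$ with probability at least $b_v(\beta)$. The expected fraction of satisfied edges is at least the left side.
\end{proof}

\section{Linear Games with Erasures}\label{sec:game}
We prove Theorem~\ref{thm:game}. The input is a system of equations $Q=0$ of degree at most $2$ in variables $X_1,\dots,X_n$. Put
\[
\mu=\lceil\log n\rceil\le r,\qquad \kappa=\lceil100/\vartheta\rceil\, r,\qquad q=2^\kappa,\qquad \F=\F_q .
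\]
The inequalities needed between the parameters are checked in Section~\ref{sec:params}.

\subsection{Pseudo-solutions and Probes}
Let $R_i$ be the space of functions $\{0,1\}^n\to\F$ given by polynomials of degree at most $i$. Since $X_k^2=X_k$ and the characteristic is $2$, squaring preserves $R_1$. So for $y\in R_1$ and $j\in\F$, the indicator function
\[
[y=j]=1+(y+j)^{q-1}=1+\prod_{i<\kappa}(y+j)^{2^i}
\]
belongs to $R_\kappa$. Put $\ell=4\kappa$, $D_1=\ell(\kappa+1)$ and $D=D_1+\kappa$.

A \emph{pseudo-solution} is an $\F$-linear map $w:R_D\to\F$ such that $w(Qh)=0$ for every equation $Q$ and every $h\in R_{D-2}$. Pseudo-solutions form a vector space $\mc W$. Evaluation at a true solution is a pseudo-solution with $w(1)=1$.

\medskip\noindent{\bf Hash functions.}
Fix distinct sets $S_1,\dots,S_n\subseteq[\mu]$. For $\xi\in\F^\mu$ let $P_\xi=\sum_k\xi^{S_k}X_k$, where $\xi^S=\prod_{i\in S}\xi_i$. A \emph{seed} is a tuple $s=(\lambda_1,\dots,\lambda_\ell,\xi^1,\dots,\xi^\ell)$ in $\mc S=\F^{\ell(\mu+1)}$. It defines
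\[
y_s=\sum_{i=1}^{\ell}\lambda_iP_{\xi^i}\in R_1 .
\]
For a fixed assignment $a$, the value $y_s(a)$ is a polynomial in $s$ of degree at most $\mu+1$.

\medskip\noindent{\bf Probes.}
Let $\nu=\lceil\log\dim R_{D_1}\rceil$. List a basis of $R_{D_1}$, padded with zeros, as $(h_\zeta)_{\zeta\in\{0,1\}^\nu}$, and extend $\zeta\mapsto h_\zeta$ multilinearly to $\F^\nu$. A \emph{probe} is a function
\[
g_{s,j,\zeta}=h_\zeta\cdot[y_s=j]\in R_D\qquad(s\in\mc S,\ j\in\F,\ \zeta\in\F^\nu).
\]

\begin{lemma}\label{lem:dense}
Suppose that the system has no solution. If $w\in\mc W$ and $w(1)\ne0$, then
\[
\Pr_{s,j,\zeta}\left[w(g_{s,j,\zeta})=0\right]\le\varepsilon_1:=\frac{2\ell\mu+\nu+1}{q}.
\]
\end{lemma}
\begin{proof}
Reveal $\xi^1,\dots,\xi^\ell$ one at a time. For $\mathbf b\in\F^i$ let $I_{\mathbf b}=\prod_{l\le i}[P_{\xi^l}=b_l]\in R_{i\kappa}$. Call $\mathbf b$ \emph{alive} if $w(I_{\mathbf b}h)\ne0$ for some $h\in R_i$. The empty tuple is alive. We show that an alive tuple usually has two alive extensions.

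Let $\mathbf b\in\F^i$ be alive, with $i<\ell$. Define functionals on $R_{i+1}$ by
\[
F(h)=w(I_{\mathbf b}h),\qquad F_k(h)=w(I_{\mathbf b}X_kh).
\]
We claim that some $F_k$ is not a multiple of $F$. Suppose instead that $F_k=a_kF$ for all $k$, and choose $h\in R_i$ with $F(h)\ne0$. Then
\[
w(I_{\mathbf b}X_kX_{k'}h)=F_k(X_{k'}h)=a_kF(X_{k'}h)=a_kF_{k'}(h)=a_ka_{k'}F(h).
\]
Taking $k=k'$ gives $a_k^2=a_k$, so $a\in\{0,1\}^n$. For every equation $Q$ we get $Q(a)F(h)=w(Q\,I_{\mathbf b}h)=0$, because $I_{\mathbf b}h\in R_{D-2}$. Thus $a$ is a solution, a contradiction.

It follows that $\sum_k\xi^{S_k}F_k$, taken modulo the span of $F$, is a nonzero polynomial in $\xi$ of degree at most $\mu$. It is nonzero at $\xi=\xi^{i+1}$ with probability at least $1-\mu/q$. For this $\xi$ and each $b\in\F$, define $F^{(b)}(h)=w(I_{\mathbf b}[P_\xi=b]h)$ on $R_{i+1}$. The extension $(\mathbf b,b)$ is alive exactly when $F^{(b)}\ne0$, and
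\[
\sum_bF^{(b)}=F,\qquad\sum_bb\,F^{(b)}=\sum_k\xi^{S_k}F_k .
\]
By the first identity, at least one extension is always alive. If only one is, the second sum is a multiple of $F$. So two extensions are alive with probability at least $1-\mu/q$.

By Markov's inequality, each step multiplies the number of alive tuples by at least $3/2$, except with probability $2\mu/q$. Hence, except with probability $2\ell\mu/q$, there are at least $(3/2)^{4\kappa}\ge q^2$ alive tuples in $\F^\ell$. For random $\lambda$ and $j$, the values $j+\langle\lambda,\mathbf b\rangle$ are uniform and pairwise independent. By Chebyshev's inequality, except with probability $1/q$ some alive $\mathbf b$ has $\langle\lambda,\mathbf b\rangle=j$.

For such a tuple, $I_{\mathbf b}\cdot[y_s=j]=I_{\mathbf b}$. Since $I_{\mathbf b}R_\ell\subseteq R_{D_1}$, the functional $h\mapsto w(h\cdot[y_s=j])$ is nonzero on $R_{D_1}$. Its value at $h_\zeta$ is then a nonzero multilinear polynomial in $\zeta$, which vanishes with probability at most $\nu/q$.
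\end{proof}

\subsection{Local Decoding of Probes}
Choose $m=O(r^2\mu)$ with $2^m\ge\dim R_D$, and large enough that an $m$-bit string can hold a flag bit, a pair $(s,j)$ and a vector $\zeta\in\{0,1\}^\nu$. This is possible because $\dim R_D\le(n+1)^D$ and $D=O(r^2)$. For $x\in\{0,1\}^m$, let $g_x$ be the probe that $x$ describes if the flag is $1$, and the constant function $1$ otherwise. Extend $x\mapsto g_x$ multilinearly to $\F^m$. Then $g_0=1$. Probes are multilinear in $\zeta$, so every probe equals $g_{x(s,j,\zeta)}$, where $x(s,j,\zeta)\in\F^m$ consists of the flag $1$, the bits of $(s,j)$, the vector $\zeta$, and zeros.

List a basis of $\mc W$, padded with zeros, as $(w_z)_{z\in\{0,1\}^m}$. Let $M(x,z)$ be the multilinear polynomial with $M(x,z)=w_z(g_x)$ for all $x\in\F^m$ and $z\in\{0,1\}^m$.

\medskip\noindent{\bf The encoding.}
Put $\Omega=\F^m\times\F^m\times\F$ and $d=4m+1$. Fix distinct $\iota_0,\dots,\iota_{m+1}\in\F$. For a polynomial $\Phi$ on $\Omega$ write $\Phi_i(x,z)=\Phi(x,z,\iota_i)$. Let $z^{i\to b}$ denote $z$ with its $i$-th coordinate set to $b$. Call $\Phi$ \emph{valid} if it has degree at most $d$ and the following hold identically:
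\begin{equation}\label{eq:sumcheck}
\begin{aligned}
\Phi_1(x,z)&=M(x,z)\,\Phi_0(0,z),\\
\Phi_{i+1}(x,z)&=\Phi_i(x,z^{i\to0})+\Phi_i(x,z^{i\to1})\qquad(1\le i\le m).
\end{aligned}
\end{equation}
Valid polynomials form a vector space. Define the linear map
\[
\Phi\mapsto w_\Phi=\sum_{z\in\{0,1\}^m}\Phi_0(0,z)\,w_z\in\mc W .
\]
For valid $\Phi$, unwinding~\eqref{eq:sumcheck} gives
\begin{equation}\label{eq:output}
\Phi_{m+1}(x,0)=\sum_{z\in\{0,1\}^m}M(x,z)\Phi_0(0,z)=w_\Phi(g_x)\qquad\text{for all }x\in\F^m .
\end{equation}
Every $w\in\mc W$ equals $w_\Phi$ for some valid $\Phi$. To see this, take $\Phi_0$ to be the multilinear extension in $z$ of the coordinates of $w$. Define the other $\Phi_i$ by~\eqref{eq:sumcheck}; they have degree at most $3m$. Then interpolate in the last variable.

\medskip\noindent{\bf Views.}
Let $x_1,\dots,x_r\in\F^m$, and put $x_0=0$. A \emph{view} for this tuple is $\omega=(x_1,\dots,x_r,x,z,p_1,p_2)$, where $x,z\in\F^m$ and $p_1,p_2\in\Omega$ are independent and uniform. It has a list of $T=3m+r+3$ \emph{special points}:
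\begin{itemize}
\item the $3m+2$ points at which the equations~\eqref{eq:sumcheck}, evaluated at $(x,z)$, read $\Phi$;
\item the $r+1$ points $(x_k,0,\iota_{m+1})$, for $0\le k\le r$.
\end{itemize}
Fix distinct $\tau_1,\dots,\tau_T\in\F$ and let $\Delta(t_1)=\prod_l(t_1-\tau_l)$. Let $\Gamma$ be the curve of degree less than $T$ for which $\Gamma(\tau_l)$ is the $l$-th special point. The view defines the surface
\[
\gamma_\omega(t_1,t_2)=\Gamma(t_1)+\Delta(t_1)\,p_1+t_2\,p_2 .
\]
A \emph{random parameter} is a uniform $t=(t_1,t_2)\in\F^2$ subject to $\Delta(t_1)\ne0$. For every such $t$, the point $\gamma_\omega(t)$ is uniform in $\Omega$ and independent of $(x_1,\dots,x_r,x,z)$.

Consider polynomials $b(t_1,t_2)$ of degree at most $dT$ in $t_1$ and at most $d$ in $t_2$. We regard $b(\tau_l,0)$ as the value that $b$ claims for the $l$-th special point. Let $\mc B_\omega$ be the space of those $b$ whose claimed values satisfy the $m+1$ linear equations~\eqref{eq:sumcheck} at $(x,z)$. Let $\dec_k(b)$ be the value claimed for $(x_k,0,\iota_{m+1})$, and put
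\[
\ev_t(b)=(\dec_0(b),\,b(t))\in\F^2 .
\]
If $\Phi$ is valid, then $\Phi\circ\gamma_\omega\in\mc B_\omega$, and~\eqref{eq:output} gives
\begin{equation}\label{eq:honest}
\dec_k(\Phi\circ\gamma_\omega)=w_\Phi(g_{x_k}),\qquad
\ev_t(\Phi\circ\gamma_\omega)=\big(w_\Phi(1),\,\Phi(\gamma_\omega(t))\big).
\end{equation}

Set
\[
\sigma=2^{-3r},\qquad\eta=\sigma^2/48,\qquad L=2/\eta^3 .
\]
In the next lemma it is important that the list does not depend on $f$.

\begin{lemma}\label{lem:local}
Draw $(x_1,\dots,x_r)$ from any distribution, and then draw a view $\omega$ for it and a random parameter $t$. For every choice of labels $b_\omega\in\mc B_\omega$ there is a set $\mc L$ of at most $L$ valid polynomials such that, for every $f:\Omega\to\F$,
\[
\Pr\left[b_\omega(t)=f(\gamma_\omega(t))\ \text{ and }\ b_\omega\notin\{\Phi\circ\gamma_\omega:\Phi\in\mc L\}\right]\le6\eta .
\]
\end{lemma}
\begin{proof}
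Write $p=\gamma_\omega(t)$. First fix one table $f$, and let $\mc L'$ be its list from Lemma~\ref{lem:list} with parameter $\eta^2$. Given $t_1$, the map $t_2\mapsto\gamma_\omega(t_1,t_2)$ is a line with independent uniform base point and direction, and $b_\omega(t_1,\cdot)$ has degree at most $d$. So, except with probability $4\eta^2$, the equality $b_\omega(t)=f(p)$ implies $b_\omega(t)=\Phi(p)$ for some $\Phi\in\mc L'$.

Fix $\Phi\in\mc L'$. If $b_\omega\ne\Phi\circ\gamma_\omega$, these two polynomials agree at $t$ with probability at most $dT/(q-T)+d/q$. If $\Phi$ is not valid, one of the identities~\eqref{eq:sumcheck} fails. That identity has degree at most $2d$, so $\Phi\circ\gamma_\omega\in\mc B_\omega$ with probability at most $2d/q$ over $(x,z)$. These two bounds add up to at most $3dT/q$. Let $\mc L(f)$ consist of the valid members of $\mc L'$. For this table $f$ and the list $\mc L(f)$, the event in the lemma has probability at most
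\[
4\eta^2+\frac2{\eta^2}\cdot\frac{3dT}q\le5\eta^2 .
\]

Now call a value $a\in\F$ \emph{popular at} $p$ if $\Pr[b_\omega(t)=a\mid\gamma_\omega(t)=p]\ge\eta$. There are at most $1/\eta$ tables $f_i$ such that every value popular at $p$ equals some $f_i(p)$. Put $\mc L=\bigcup_i\mc L(f_i)$, which has size at most $2/\eta^3$. Let $f$ be arbitrary. The probability that $b_\omega(t)=f(p)$ with $f(p)$ not popular is at most $\eta$. If the value is popular, then $b_\omega(t)=f_i(p)$ for some $i$. The total probability is therefore at most $\eta+5\eta^2/\eta=6\eta$.
\end{proof}

\subsection{The Game}
\noindent{\bf Vertices and labels.}
A vertex $u\in U$ is a triple $(s_0,s_1,p)\in\mc S\times\mc S\times\Omega$. It describes a line of seeds $\theta\mapsto s_0+\theta s_1$ and a point. Its label is a tuple $\alpha=(\alpha^0,\dots,\alpha^{2r})$, where $\alpha^i$ is a pair of polynomials in $\F[\theta]$ of degree at most $i(\mu+1)$. In particular, $\alpha^0$ does not depend on $\theta$. We require the first coordinate of $\alpha^0$ to lie in $\F_2$, and define $\chi(\alpha)$ to be that coordinate. These tuples form the $\F_2$-space $\mc A$.

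A vertex $v\in V$ consists of a seed $s$, pairs $(j_k,\zeta_k)\in\F\times\F^\nu$ for $k\in[r]$, and a view $\omega$ for the tuple $x_k=x(s,j_k,\zeta_k)$. Its label is a tuple $\beta=(\beta^0,\dots,\beta^{2r})\in\mc B_\omega^{2r+1}$. To have one space $\mc B$ for all $v$, as Definition~\ref{def:game} asks, take all $(2r+1)$-tuples of polynomials obeying the degree bounds. For each $v$, fix a linear projection of $\mc B$ onto $\mc B_\omega^{2r+1}$ and apply it to the label first. We suppress this projection.

For a polynomial $G=\sum_iG_iY^i\in\F[Y]$ of degree at most $2r$, write
\[
\alpha(G;\theta)=\sum_iG_i\,\alpha^i(\theta)\in\F^2,\qquad\beta(G)=\sum_iG_i\,\beta^i\in\mc B_\omega .
\]

\medskip\noindent{\bf Edges.}
There is one edge for each outcome of the following choices, all uniform.
\begin{itemize}
\item[1.] Choose $s_0,s_1\in\mc S$ and $\theta\in\F$. Put $s=s_0+\theta s_1$.
\item[2.] Choose $(j_k,\zeta_k)$ for $k\in[r]$, and a view $\omega$ for the resulting tuple. This determines $v$.
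\item[3.] Choose a random parameter $t$. Put $p=\gamma_\omega(t)$ and $u=(s_0,s_1,p)$.
\item[4.] Choose $K\subseteq[r]$. Put $\Pi_K(Y)=\prod_{k\in K}(Y-j_k)$.
\end{itemize}
The maps of this edge are
\begin{align*}
\phi_e(\alpha)&=\Big(\big(\alpha(Y^i\Pi_K;\theta)\big)_{0\le i\le r}\,,\ \ 0\Big),\\
\psi_e(\beta)&=\Big(\big(\ev_t(\beta(Y^i\Pi_K))\big)_{0\le i\le r}\,,\ \ \big(\mathbf 1_{k\in K}\cdot\dec_k(\beta^i)\big)_{k\in[r],\,0\le i\le2r}\Big).
\end{align*}
Thus the edge is satisfied exactly when both of the following hold:
\begin{align}
\alpha_u(G\Pi_K;\theta)&=\ev_t(\beta_v(G\Pi_K))&&\text{for all $G$ of degree at most $r$},\label{eq:agree}\\
\dec_k(\beta_v^i)&=0&&\text{for all $k\in K$ and all $i$}.\label{eq:zero}
\end{align}
Each endpoint of a random edge is uniform, so the graph is bi-regular.

\subsection{Analysis: YES Case}
Let $a$ be a solution, and let $\Phi$ be a valid polynomial for which $w_\Phi$ is evaluation at $a$. Use the labels
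\[
\alpha_u^i(\theta)=y_{s_0+\theta s_1}(a)^i\cdot(1,\Phi(p)),\qquad\beta_v^i=y_s(a)^i\cdot(\Phi\circ\gamma_\omega).
\]
They obey the degree bounds, and $\chi(\alpha_u)=1$. Consider an edge and put $y=y_s(a)$. By~\eqref{eq:honest}, both sides of~\eqref{eq:agree} equal $G(y)\Pi_K(y)\cdot(1,\Phi(p))$, and $\dec_k(\beta_v^i)=y^i\,g_{s,j_k,\zeta_k}(a)$.

If $y\ne j_k$ for every $k\in K$, then~\eqref{eq:zero} holds and the edge is satisfied. Otherwise $\Pi_K(y)=0$, and the edge is erased. This proves part (a).

\subsection{Analysis: NO Case}
Assume that the system has no solution, and that some labeling satisfies more than a $2^{1-r}$ fraction of the edges. We derive a contradiction in four steps.

\medskip\noindent{\bf Step 1: a checked probe that is absent from the multiplier.}
Fix the choices in items 1--3 of the edge distribution. If at most one set $K$ gives a satisfied edge, the conditional success probability is at most $2^{-r}$. So with probability at least $2^{-r}$, two distinct sets both give satisfied edges. Some index lies in one of these sets and not in the other.

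For $K\subseteq[r]$ and $k\notin K$, let $\mc E_{K,k}$ be the event, over items 1--3, that~\eqref{eq:agree} holds for $K$ and that $\dec_k(\beta_v^i)=0$ for all $i$. We have shown that the union of these events has probability at least $2^{-r}$. There are at most $r2^r\le2^{2r}$ of them. So we can fix $K$ and $k\notin K$ such that $\mc E=\mc E_{K,k}$ has probability at least $\sigma$.

\medskip\noindent{\bf Step 2: two coprime multipliers.}
Let
\[
J=(j_l)_{l\in K},\qquad X=(s_0,s_1,\theta,p,j_k,\zeta_k).
\]
These are independent, because $k\notin K$ and $p$ is independent of the probes. All coordinates of $X$ are independent and uniform. Put $\pi(X,J)=\Pr[\mc E\mid X,J]$. For independent copies $J,J'$, Cauchy--Schwarz gives
\[
\E_{J,J'}\E_X[\pi(X,J)\pi(X,J')]=\E_X\big[(\E_J\,\pi(X,J))^2\big]\ge\sigma^2 .
\]
The tuples $J$ and $J'$ have an entry in common with probability at most $r^2/q\le\sigma^2/2$. So we can fix $J$ and $J'$ whose multipliers $\Pi$ and $\Pi'$ are coprime and for which
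\begin{equation}\label{eq:pipi}
\E_X[\pi(X,J)\pi(X,J')]\ge\sigma^2/2 .
\end{equation}
By B\'ezout's identity there are $G,G'$ of degree at most $r$ such that $H=G\Pi$ and $H'=G'\Pi'$ satisfy $H+H'=1$.

\medskip\noindent{\bf Step 3: removing the multipliers.}
Condition on $J$. For each seed $s$, apply Lemma~\ref{lem:local} to the conditional distribution of $(x_1,\dots,x_r)$ given $s$ and $J$, with the labels $b_\omega=\beta_v(H)$. Here $v$ is determined by $s$ and $\omega$. We obtain a list $\mc L_s$. It depends on $s$, but not on the line $(s_0,s_1)$ through $s$, and not on the probe $(j_k,\zeta_k)$.

Call $X$ \emph{good for} $J$ if some $\Phi\in\mc L_s$ satisfies
\[
\alpha_u(H;\theta)=(w_\Phi(1),\Phi(p))\qquad\text{and}\qquad w_\Phi(g_{s,j_k,\zeta_k})=0 .
\]
This is a property of $X$ alone, since $X$ determines $s$ and $u$.

Fix $(s_0,s_1,\theta)$; given $s$, this does not affect the distribution of $(\omega,t)$. Let $f(p)$ be the second coordinate of $\alpha_{(s_0,s_1,p)}(H;\theta)$. If $\mc E$ occurs, then $b_\omega(t)=f(p)$ by~\eqref{eq:agree}, and $\dec_k(b_\omega)=0$. If in addition $b_\omega=\Phi\circ\gamma_\omega$ for some $\Phi\in\mc L_s$, then $X$ is good for $J$, by~\eqref{eq:agree} and~\eqref{eq:honest}. Lemma~\ref{lem:local} therefore gives
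\[
\E_X\big[\pi(X,J)\cdot\mathbf 1[X\text{ is not good for }J]\big]\le6\eta .
\]
The same argument for $J'$ and $H'$ gives lists $\mc L'_s$ and the same bound. Together with~\eqref{eq:pipi}, this shows that $X$ is good for both $J$ and $J'$ with probability at least $\sigma^2/2-12\eta=\sigma^2/4$.

Let $\mc M_s=\{\Phi+\Phi':\Phi\in\mc L_s,\ \Phi'\in\mc L'_s\}$, a set of at most $L^2$ valid polynomials. Since $H+H'=1$, we have $\alpha_u(H;\theta)+\alpha_u(H';\theta)=\alpha_u^0$. Adding the two conditions for goodness, we conclude that with probability at least $\sigma^2/4$ over $X$,
\begin{equation}\label{eq:key}
\exists\,\Psi\in\mc M_s:\qquad\alpha_u^0=(w_\Psi(1),\Psi(p))\quad\text{and}\quad w_\Psi(g_{s,j_k,\zeta_k})=0 .
\end{equation}

\medskip\noindent{\bf Step 4: one pseudo-solution for many seeds.}
Choose $u$, and then two independent triples $(\theta,j,\zeta)$ and $(\theta',j',\zeta')$. Let $s,s'$ be the corresponding seeds on the line of $u$. By Cauchy--Schwarz, \eqref{eq:key} holds for both triples with probability at least $\sigma^4/16$. The pair $\alpha_u^0$ is the same for both, and its first coordinate is $\chi(\alpha_u)=1$. So with that probability there are $\Psi\in\mc M_s$ and $\Psi'\in\mc M_{s'}$ with
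\begin{equation}\label{eq:final}
\Psi(p)=\Psi'(p),\qquad w_{\Psi'}(1)=1,\qquad w_\Psi(g_{s,j,\zeta})=0 .
\end{equation}

We now bound the probability of~\eqref{eq:final} from above. The event $\theta=\theta'$ has probability $1/q$. Conditioned on $\theta\ne\theta'$, the variables $s,s',p,j,\zeta$ are independent and uniform. There are two cases.
\begin{itemize}
\item Some $\Psi\ne\Psi'$ from the two lists agree at $p$. This has probability at most $L^4d/q$.
\item Some $\Psi'\in\mc M_{s'}$ has $w_{\Psi'}(1)=1$ and $w_{\Psi'}(g_{s,j,\zeta})=0$. The list $\mc M_{s'}$ is independent of $(s,j,\zeta)$, so by Lemma~\ref{lem:dense} this has probability at most $L^2\varepsilon_1$.
\end{itemize}
Consequently
\begin{equation}\label{eq:contra}
\frac{\sigma^4}{16}\le\frac1q+\frac{L^4d}q+L^2\varepsilon_1 ,
\end{equation}
which is false for our parameters. This proves part (b).

\subsection{Analysis: Mixing}
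Let $F:U\to\mathbb R$ have mean zero. By Cauchy--Schwarz, part (c) follows once we show
\[
\E_v\big[(\E[F(u)\mid v])^2\big]\le\frac2q\,\E[F^2].
\]
The left side equals $\E[F(u)F(u')]$, where $u,u'$ are the endpoints of two edges chosen independently at the same $v$. Let $t,t'$ be their parameters. The vectors $(\Delta(t_1),t_2)$ and $(\Delta(t_1'),t_2')$ are linearly dependent with probability $1/q$. Each of $u,u'$ is uniform given $(t,t')$, so this case contributes at most $\E[F^2]/q$.

Otherwise the two points $p,p'$ are independent, uniform, and independent of the two lines of seeds. Let $\bar F(s_0,s_1)=\E_p[F(s_0,s_1,p)]$ and $G(s)=\E[\bar F\mid s]$. This case contributes at most $\E[G^2]$. The function $G$ has mean zero, and the points $s_0+\theta s_1$ for $\theta\in\F$ are pairwise independent. Hence
\[
\E[G^2]=\E\big[\bar F(s_0,s_1)\cdot\E_\theta G(s_0+\theta s_1)\big]\le\sqrt{\E[F^2]}\cdot\sqrt{\E[G^2]/q},
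\]
and $\E[G^2]\le\E[F^2]/q$, as required.

\subsubsection{Choice of parameters}\label{sec:params}
The quantities $m,d,T,\nu$ and $\ell\mu$ are all $O(r^2\mu)$. For $r_0$ large, each of $d+1$, $T$ and $2\ell\mu+\nu+1$ is therefore at most $2^r$. Also $\eta^2\ge2^{-13r}$, $L\le2^{19r}$ and $q\ge2^{100r/\vartheta}\ge2^{100r}$. This gives all the inequalities used above:
\[
\eta^2\ge2\Big(\frac{d+1}q\Big)^{\vartheta/2},\qquad q\ge\frac{6dT}{\eta^4},\qquad\frac{r^2}q\le\frac{\sigma^2}2,\qquad\sqrt{2/q}\le2^{1-r}.
\]
The right side of~\eqref{eq:contra} is at most $3\cdot2^{-23r}$ and the left side is $2^{-12r-4}$, so~\eqref{eq:contra} is indeed false.

An edge is described by $O(r^4\mu)$ bits. Over $\F_2$, the spaces $\mc A$ and $\mc C$ have dimension $O(r^3\mu)$, and
\[
\dim\mc B=(2r+1)(dT+1)(d+1)\kappa=O(r^8\mu^3).
\]
A basis of $\mc W$ and the polynomial $M$ can be computed by linear algebra in time $2^{O(m)}$. So the size of the game and the time to construct it are $2^{O(r^8\mu^3)}$. Theorem~\ref{thm:game} follows.

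\section{Satisfiable {\sc Max-E3-SAT}}\label{sec:sat}
Take a game from Theorem~\ref{thm:game}. For an edge $e$ define the subspace
\[
\Lambda_e=\{(\lambda\circ\phi_e,\ \lambda\circ\psi_e):\lambda\in\mc C^*\}\subseteq\mc A^*\times\mc B^* .
\]
The proof has three kinds of bits:
\begin{itemize}
\item $A(u,x)$ for $u\in U$ and $x\in\mc A^*$. These are folded: one bit is stored for each pair $\{x,x+\chi\}$, and $A(u,x+\chi)=A(u,x)+1$.
\item $B(v,y)$ for $v\in V$ and $y\in\mc B^*$.
\item $Z(e,Q,b)$ for each edge $e$, each coset $Q$ of $\Lambda_e$, and each $b\in\F_2$.
\end{itemize}

\noindent{\bf PCP Verifier.}
\begin{itemize}
\item[1.] Choose $e=(u,v)$, $x\in\mc A^*$ and $y\in\mc B^*$ uniformly. Put $Q=(x,y)+\Lambda_e$.
\item[2.] Read $b=B(v,y)$.
\item[3.] Accept if $A(u,x)\ne Z(e,Q,b)$.
\end{itemize}
As in~\cite{GLST98}, the first bit read selects which comparison is made.

The formula has the following two clauses for each $(e,x,y)$ and each $b\in\F_2$:
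\[
(B(v,y)\ne b)\vee A(u,x)\vee Z(e,Q,b),\qquad(B(v,y)\ne b)\vee\neg A(u,x)\vee\neg Z(e,Q,b).
\]
Each clause has three distinct variables. Of the four clauses belonging to $(e,x,y)$, exactly one is violated if the verifier rejects, and none is violated if it accepts.

\subsection{Analysis: YES Case}
Take a labeling in which every edge is satisfied or erased. Set $A(u,x)=x(\alpha_u)$ and $B(v,y)=y(\beta_v)$. The table $A$ is folded because $\chi(\alpha_u)=1$.

If $e$ is satisfied, then $x(\alpha_u)+y(\beta_v)$ is constant on each coset $Q$, and we set
\[
Z(e,Q,b)=1+x(\alpha_u)+y(\beta_v)+b .
\]
Otherwise $e$ is erased. Then $x(\alpha_u)$ itself is constant on $Q$, and we set $Z(e,Q,b)=1+x(\alpha_u)$. In both cases $Z(e,Q,B(v,y))=1+A(u,x)$. The verifier always accepts, and all clauses are satisfied.

\subsection{Analysis: NO Case}
Fix a proof. Write $F_u(x)=(-1)^{A(u,x)}$, $G_v(y)=(-1)^{B(v,y)}$ and $Z_b=(-1)^{Z(e,Q,b)}$. The verifier accepts with probability
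\[
\frac12-\frac12\,\E\left[F_u(x)\left(\frac{Z_0+Z_1}2+G_v(y)\,\frac{Z_0-Z_1}2\right)\right].
\]
Since $Z_0$ and $Z_1$ depend only on $(e,Q)$, this is at most
\begin{equation}\label{eq:accept}
\frac12+\frac12\,\E_{e,Q}\Big|\E[F_u(x)\mid e,Q]\Big|+\frac12\,\E_{e,Q}\Big|\E[F_u(x)G_v(y)\mid e,Q]\Big| .
\end{equation}
Averaging over cosets of $\Lambda_e$ preserves the character indexed by $(\alpha,\beta)$ if $\phi_e(\alpha)=\psi_e(\beta)$, and annihilates it otherwise. Folding gives $\wh F_u(\alpha)=0$ unless $\chi(\alpha)=1$. By Parseval's identity and Lemma~\ref{lem:decode},
\[
\E_{e,Q}\Big[\big(\E[F_u(x)G_v(y)\mid e,Q]\big)^2\Big]
=\E_e\Bigg[\sum_{\substack{\chi(\alpha)=1\\ \phi_e(\alpha)=\psi_e(\beta)}}\wh F_u(\alpha)^2\,\wh G_v(\beta)^2\Bigg]\le\delta .
\]
The same calculation applies with every $G_v$ replaced by the constant $1$. So both expectations in~\eqref{eq:accept} are at most $\sqrt\delta$. The verifier accepts with probability at most $\frac12+\sqrt\delta$, and the fraction of satisfied clauses is at most
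\[
1-\frac14\Big(\frac12-\sqrt\delta\Big)=\frac78+\frac{\sqrt\delta}4 .
\]

\subsubsection{Choice of parameters}\label{sec:final}
Given $c<1/8$, choose an integer $C$ with $c\,(8+3/C)<1$, and put $r=\lceil\log n\rceil^C$. We may assume that $n$ is large. The reduction runs in quasi-polynomial time, and its output has size $N$ with $\log N=O(r^{8+3/C})$. Thus $(\log N)^c=o(r)$, and every quantity of the form $2^{-\Omega(r)}$ is eventually smaller than $2^{-(\log N)^c}$. This holds whether $N$ counts variables or constraints. Theorems~\ref{thm:sat} and~\ref{thm:pcp} follow.

\section{Satisfiable {\sc Max-E$k$-Set-Splitting} and Independent Sets}\label{sec:split}
Fix $k\ge4$ and take a game from Theorem~\ref{thm:game}. As in~\cite{Sak14}, a hyperedge contains two pairs of vertices, and the honest coloring separates at least one pair. Uniformity above $4$ is obtained by adding random vertices, following~\cite{Gur04}.

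\medskip\noindent{\bf Vertices.}
Let $\mc H=U\times\mc A^*\times V\times\mc B^*$. The vertex set is $\mc H\times[k^22^r]$. The second factor serves only to make the vertices of a hyperedge distinct.

\medskip\noindent{\bf Hyperedges.}
There is one hyperedge for each outcome of the following uniform choices.
\begin{itemize}
\item[1.] Choose an edge $e=(u,v)$ and $\lambda\in\mc C^*$.
\item[2.] Choose $u'\in U$, $v'\in V$, $x,x'\in\mc A^*$ and $y,y'\in\mc B^*$ independently. Put
\begin{align*}
z_1&=(u,x,v',y'),&z_2&=(u,\ x+\chi+\lambda\circ\phi_e,\ v',y'),\\
z_3&=(u',x',v,y),&z_4&=(u',x',v,\ y+\lambda\circ\psi_e).
\end{align*}
\item[3.] Choose $z_5,\dots,z_k\in\mc H$ independently, and distinct $n_1,\dots,n_k\in[k^22^r]$.
\item[4.] Output $\{(z_1,n_1),\dots,(z_k,n_k)\}$.
\end{itemize}

\subsection{Analysis: YES Case}
Give every copy of $(u,x,v,y)$ the color $x(\alpha_u)+y(\beta_v)\in\F_2$. The colors of $z_1$ and $z_2$ differ by $1+\lambda(\phi_e(\alpha_u))$. Those of $z_3$ and $z_4$ differ by $\lambda(\psi_e(\beta_v))$. If $e$ is satisfied, exactly one of these differences is $1$. If $e$ is erased, the first is $1$. No hyperedge is monochromatic.

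\subsection{Analysis: NO Case}
Let $S$ be a set containing a $\rho$ fraction of the vertices. Let $f(z)$ be the fraction of the copies of $z\in\mc H$ that lie in $S$. The distribution of $(n_1,\dots,n_k)$ is within statistical distance $2^{-r}\le\delta$ of independent choices. So the fraction of hyperedges contained in $S$ is at least
\begin{equation}\label{eq:count}
\rho^{k-4}\,\E[f(z_1)f(z_2)f(z_3)f(z_4)]-\delta .
\end{equation}

Define
\[
a_u(\alpha)=\E_{v',y'}\Big[\wh{f(u,\cdot,v',y')}(\alpha)^2\Big],\qquad
b_v(\beta)=\E_{u',x'}\Big[\wh{f(u',x',v,\cdot)}(\beta)^2\Big].
\]
By Parseval's identity each of these has sum at most $1$. Given $e$ and $\lambda$, the pairs $(z_1,z_2)$ and $(z_3,z_4)$ are independent, and
\begin{align*}
\E[f(z_1)f(z_2)\mid e,\lambda]&=\sum_\alpha a_u(\alpha)(-1)^{\chi(\alpha)+\lambda(\phi_e(\alpha))},\\
\E[f(z_3)f(z_4)\mid e,\lambda]&=\sum_\beta b_v(\beta)(-1)^{\lambda(\psi_e(\beta))}.
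\end{align*}
Multiplying and averaging over $\lambda$ and $e$ gives
\[
\E[f(z_1)f(z_2)f(z_3)f(z_4)]=\E_e\Bigg[\sum_{\phi_e(\alpha)=\psi_e(\beta)}(-1)^{\chi(\alpha)}a_u(\alpha)b_v(\beta)\Bigg].
\]
The terms with $\chi(\alpha)=1$ contribute at least $-\delta$, by Lemma~\ref{lem:decode}. The other terms are nonnegative, and we keep only the one with $\alpha=0$ and $\beta=0$.

Let $\rho_u$ be the mean of $f$ over the elements of $\mc H$ with first coordinate $u$. Let $\rho_v$ be its mean over those with third coordinate $v$. Then $a_u(0)\ge\rho_u^2$ and $b_v(0)\ge\rho_v^2$. Both $\rho_u$ and $\rho_v$ have average $\rho$, so mixing gives $\E_e[\rho_u\rho_v]\ge\rho^2-\delta$. Therefore
\[
\E_e[a_u(0)b_v(0)]\ge\big(\E_e[\rho_u\rho_v]\big)^2\ge\rho^4-2\delta .
\]
By~\eqref{eq:count}, the set $S$ contains at least a $\rho^k-4\delta$ fraction of the hyperedges.

Applying this to both parts of a partition shows that the fraction of hyperedges not split is at least
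\[
\rho^k+(1-\rho)^k-8\delta\ge2^{1-k}-8\delta .
\]
Applying it to an independent set, with $k=4$, shows that its relative size is at most $(4\delta)^{1/4}$.

\subsubsection{Choice of parameters}
For fixed $k$, the hypergraph has size $2^{O(r^8\log^3n)}$. The three error terms $4\delta$, $8\delta$ and $(4\delta)^{1/4}$ are all $2^{-\Omega(r)}$. Choosing $r$ as in Section~\ref{sec:final} proves Theorems~\ref{thm:density}, \ref{thm:split} and~\ref{thm:is}.

\end{document}
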